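\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\K{{\mathbb K}}
\def\cI{{\mathcal I}}
\def\cT{{\mathcal T}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cV{{\mathcal V}}
\def\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\init}{in}

\begin{document}

\title{Subalgebraic Almost-Extremals for Radon-like Transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{An extremal problem}
Let $X\subset\R^d$ and $X^\star\subset\R^{d_\star}$ be open balls. Let $\cI\subset X\times X^\star$ be a nonempty smooth submanifold whose projections $\pi,\pi^\star$ to the two factors are submersions, and let $\sigma$ be a measure on $\cI$ with smooth positive density. The number of incidences between two sets is
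\[
\cT(E,E^\star)=\sigma\big(\cI\cap(E\times E^\star)\big).
\]
It equals $\langle T\chi_{E^\star},\chi_E\rangle$, where $T$ is the generalized Radon transform defined by $\cI$. We study the function
\[
\Lambda(t,t_\star)=\sup\big\{\cT(E,E^\star):|E|=t,\ |E^\star|=t_\star\big\}.
\]
The manifold $\cI$ is called $L^p$-improving if
\begin{equation}\label{improving}
\cT(E,E^\star)\le C|E|^\alpha|E^\star|^{\alpha_\star}
\end{equation}
for all measurable $E,E^\star$, for some $\alpha,\alpha_\star\in(0,1)$ with $\alpha+\alpha_\star>1$.

The problem is local. We adopt the usual convention that $\cI$ is the part over $X\times X^\star$ of a closed submanifold $\tilde\cI$ of a neighborhood of $\overline{X\times X^\star}$, and that all hypotheses hold on compact subsets of $\tilde\cI$.

\subsection{Main result}
For convolution with a measure on the paraboloid, Christ \cite{christ} exhibited a finite-dimensional family of pairs which attain $\Lambda$ up to a constant factor, and proved that all quasiextremal pairs are related to these. In the last section of that paper he asked what remains true for a general $\cI$. He proposed that every $L^p$-improving incidence manifold might have \emph{subalgebraic almost-extremals}. This means that for each $(t,t_\star)$, sets of bounded algebraic complexity attain $\Lambda(t,t_\star)$ up to an arbitrarily small power. We prove that this is so.

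We use the term semialgebraic for such sets. A set has \emph{complexity at most $N$} if it is a Boolean combination of at most $N$ sets $\{p>0\}$, with each $p$ a polynomial of degree at most $N$.

\begin{theorem}\label{main}
Let $\cI$ be $L^p$-improving. For each $\eps>0$ there exist $N<\infty$ and $c>0$ such that whenever $0<t\le|X|$ and $0<t_\star\le|X^\star|$, there are semialgebraic sets $E\subset X$ and $E^\star\subset X^\star$ of complexity at most $N$ satisfying
\[
|E|=t,\qquad |E^\star|=t_\star,\qquad
\cT(E,E^\star)\ge c\,(tt_\star)^\eps\Lambda(t,t_\star).
\]
\end{theorem}

The dimensions of $X$, $X^\star$ and $\cI$ are arbitrary, and $\cI$ need only be $C^\infty$.

\subsection{A theorem about sets}
Theorem~\ref{main} comes from a rearrangement principle which involves no curvature and allows any number of maps. Write $Q=[-1,1]^n$, and write $S^\delta=S+[-\delta,\delta]^l$ for $S\subset\R^l$.

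\begin{theorem}\label{model}
Given $n,m\ge1$ and $\eps>0$, there exists $k$ such that the following holds for every $D$ and all $0<\delta<\delta_0(n,m,\eps,D)$. For $1\le j\le m$ let $\pi_j:\R^n\to\R^{d_j}$, $1\le d_j\le n$, be polynomial maps whose degrees and coefficients are bounded by $D$. Let $W\subset Q$ be semialgebraic of complexity at most $D$, and let $\Omega\subset W$ be measurable with $|\Omega|\ge\delta^n$. Then there is a polynomial map $\Phi:Q\to W$ of degree at most $k$ whose image $B$ satisfies
\begin{equation}\label{modelbounds}
|B|\ge\delta^\eps|\Omega|
\quad\text{and}\quad
|\pi_j(B)|\le\delta^{-\eps}\,|\pi_j(\Omega)^\delta|\ \text{ for all }j.
\end{equation}
\end{theorem}

Thus a single polynomial image of a cube matches a given set, however fractal or arithmetic, under all the maps at once.

\subsection{Nilpotent groups}
In the presence of symmetry, $B$ can be described explicitly. Let $G$ be a simply connected nilpotent Lie group, identified with its Lie algebra $\R^n$ by the exponential map. Let $H_j$ be closed connected subgroups. In Malcev coordinates the quotient maps $\pi_j:G\to G/H_j=\R^{d_j}$ are polynomial. The paraboloid corresponds to the Heisenberg group \cite[\S2.2]{christ}.

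\begin{theorem}\label{nilpotent}
For these maps, any $\eps>0$, all sufficiently small $\delta$, and any $\Omega\subset Q$ with $|\Omega|\ge\delta^n$, the inequalities \eqref{modelbounds} hold for some linear image $B\subset Q$ of $Q$ satisfying $[B,B]\subset B$.
\end{theorem}

\section{Comments}

\subsection{Earlier work}
Christ, Nagel, Stein and Wainger \cite{cnsw} showed that the $L^p$-improving property is equivalent to a bracket condition. The sharp exponents, except for endpoints, were found by Seeger \cite{seeger} for curves in the plane. Tao and Wright \cite{tw} found them whenever both projections have one-dimensional fibers, and Stovall \cite{stovallmulti} treated the multilinear analogue. The relevant sets in those last two works are Carnot--Carath\'eodory balls. For fibers of higher dimension, quasiextremals are understood for the paraboloid \cite{christ} and the sphere \cite{stovallsphere}. Gressman \cite{gressman} characterized boundedness for algebraic incidence relations of any dimension, for exponents on one scaling line.

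By Theorem~\ref{main}, it suffices to test \eqref{improving} on semialgebraic pairs if endpoints are disregarded. But inequalities of that form see only the concave envelope of $\log\Lambda$ as a function of $(\log t,\log t_\star)$. Christ's question concerns $\Lambda$ itself, and most of our work is needed for this reason. We do not treat endpoints, and we do not describe all quasiextremal pairs.

\subsection{The method}
In \S\ref{section:chain} we associate to $\Omega$ boundedly many simple sets whose \emph{geometric means} satisfy \eqref{modelbounds}. These must then be replaced by a single set.

Over the real numbers such averaging is impossible in general. Take $\pi(x)=(|x|^2-r^2)^2$ on $[-1,1]^3$, with $r$ small. The shell $S=\{||x|^2-r^2|\le r^4\}$ has $|S|\sim r^5$ and $|\pi(S)|=r^8$. A geometric mean of $S$ and the cube would have measure $r^{5/2}$ and image of measure $r^4$. However, the pushforward of Lebesgue measure has density $O(ry^{-1/2}+y^{-1/4})$, so $|\pi(B)|\le r^4$ forces $|B|\lesssim r^3$.

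We show that averaging is possible for sets which pass through \emph{generic} points. The average is first formed over $\C$, by letting several points collide in a space of jets (\S\ref{section:fusion}). The result may have almost no real points. We therefore maximize a strictly concave functional among all complex competitors through generic points. A near maximizer is close to its complex conjugate, and this yields a real set (\S\ref{section:descent}).

Several ingredients are adapted from other sources. The selection of a set on which $\Omega$ does not concentrate descends from \cite{tw} and \cite[\S5]{christ}; here the exponent in that selection runs through the whole interval $[0,1]$. The correspondence between orders of Jacobians and codimensions in jet spaces is standard in singularity theory \cite{elm}. Collision of points is the basis of the factorization structures of \cite{bd}. Uniqueness of an optimizer was used to obtain rationality by Kempf \cite{kempf}. Convexity and uniqueness theorems of a related kind for valuations appear in \cite{xz,blq}.

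\section{Semialgebraic sets}

A quantity is called \emph{bounded} if it has an upper bound depending only on fixed parameters such as $n,m,\eps,D$. The symbols $\lesssim$ and $\sim$ allow bounded factors, and $\delta$ is always small in terms of all bounded quantities. Constants in the notation $O(\cdot)$, when it occurs in an exponent, depend only on $n,m$. Let $\cN(S)$ be the number of cubes of the $\delta$-grid which meet $S$.

We use the following facts about semialgebraic sets of bounded complexity in a bounded region.
\begin{enumerate}
\item Sets defined from them by first order formulas of bounded length have bounded complexity. Semialgebraic maps of bounded complexity have sections of bounded complexity over their images \cite{bcr}.
\item If $\dim S\le e$, then the $e$-dimensional measure of $S$ is bounded. Moreover $|(\partial S)^\rho|\lesssim\rho$ for $\rho\le1$ \cite{yc}.
\item (Yomdin--Gromov lemma \cite{gromov,bn}.) For each fixed $r$, a nonempty such set $S\subset Q$ is the union of the images of boundedly many maps $(0,1)^n\to S$ whose derivatives of order at most $r$ are bounded.
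\end{enumerate}

For a polynomial map $F:\R^l\to\R^e$ with $l\ge e$, let $J(F)$ be the largest absolute value of a coefficient of an $e\times e$ minor of $DF$.

\begin{lemma}\label{volume}
If $F$ has bounded degree, then $|F([-1,1]^l)|\sim J(F)$. If also $l=e$, then $|F(A)|\sim\int_A|\det DF|$ for measurable $A$.
\end{lemma}

\begin{proof}
The second assertion follows from the area formula and B\'ezout's theorem. Applying it on a suitable slice parallel to $e$ coordinate axes gives the lower bound in the first. For the upper bound, apply the area formula on a semialgebraic section of $F|_{[-1,1]^l}$, which has bounded $e$-dimensional measure.
\end{proof}

\begin{lemma}\label{cover}
Let $\eta>0$ and $k\ge2n/\eta$. If $A\subset Q$ has bounded complexity and $\rho$ is small, there are at most $\rho^{-\eta}$ polynomial maps $\Phi_\nu:\R^n\to\R^n$ of degree at most $k$ such that $\Phi_\nu(Q)\subset A^\rho$ and $A\subset\bigcup_\nu\Phi_\nu(Q)^\rho$.
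\end{lemma}

\begin{proof}
Use fact (3) with $r=k+1$. Divide $(0,1)^n$ into cubes of side about $\rho^{\eta/2n}$, and on each cube replace each map by its Taylor polynomial of degree $k$. The error is $\lesssim\rho^{(k+1)\eta/2n}$, hence less than $\rho/2$.
\end{proof}

It will be important that $k$ does not depend on the complexity of $A$.

\section{Approximation by a chain of cells}\label{section:chain}

A \emph{cell of degree $k$} is a set $S=\Phi(Q)^\delta$, where $\Phi:Q\to2Q$ is polynomial of degree at most $k$. It is the image of $Q\times Q$ under the \emph{cell map} $F(u,w)=\Phi(u)+\delta w$. In this section the $\pi_j$ are polynomial maps with bounded degrees and coefficients. By Lemma~\ref{volume},
\begin{equation}\label{celldata}
J(F)\sim\delta^n\cN(S),\qquad J(\pi_j\circ F)\lesssim\delta^{d_j}\cN(\pi_jS).
\end{equation}

\begin{proposition}\label{chain}
There exist $k,M$, depending only on $n,m,\eps$, such that for small $\delta$ and any nonempty $\Omega\subset Q$ there are cells $S_1,\dots,S_M$ of degree $k$, each meeting $\Omega$, with
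\[
\prod_{i=1}^M\cN(S_i)^{1/M}\ge\delta^\eps\cN(\Omega),\qquad
\prod_{i=1}^M\cN(\pi_jS_i)^{1/M}\le\delta^{-\eps}\cN(\pi_j\Omega)\ \text{ for all }j.
\]
\end{proposition}

Fix a small $\gamma>0$. Put $\eta=\gamma^2/2$ and $k=\lceil2n/\eta\rceil$.

\begin{lemma}\label{selection}
Let $P\subset Q$ be finite and nonempty, and let $0\le s\le1$. There are a cell $S$ and a nonempty set $P'\subset P\cap S$ such that
\begin{align}
\#P'&\ge\delta^{O(\gamma)}\big(\cN(S)/\cN(S_0)\big)^s\,\#P,\label{large}\\
\#(P'\cap\pi_j^{-1}E)&\le\delta^{-O(\gamma)}\big(\cN(E)/\cN(\pi_jS)\big)^s\,\#P'\label{spread}
\end{align}
for every cell $S_0\supset P$, every $j$, and every set $E$ of bounded complexity.
\end{lemma}

\begin{proof}
Set $\omega(A)=\cN(A)^s\prod_j\cN(\pi_jA)^\gamma$, and choose a cell $S$ which maximizes $\#(P\cap S)/\omega(S)$. By Lemma~\ref{cover}, a nonempty set $A\subset Q$ of bounded complexity is covered by at most $\delta^{-\eta}$ cells contained in $A^{2\delta}$. Hence
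\begin{equation}\label{frostman}
\#(P\cap A)\lesssim\delta^{-\eta}\,\frac{\omega(A)}{\omega(S)}\,\#(P\cap S).
\end{equation}
Let $\nu(A)$ be the supremum of $\delta^{-n}J(F)$ over all cell maps with image in $A^{2\delta}$. The same covering and \eqref{celldata} give
\[
\delta^\eta\cN(A)\lesssim\nu(A)\lesssim\cN(A).
\]
Unlike $\cN$, the function $\nu$ is semialgebraic in semialgebraic families.

For $x\in S\cap Q$ let $L_j(x)=S\cap Q\cap\pi_j^{-1}(\{\pi_jx\}^\delta)$, and put
\[
A_j=\big\{x\in S\cap Q:\ \nu(L_j(x))\ge\delta^{-\gamma}\cN(S)/\cN(\pi_jS)\big\}.
\]
This set has bounded complexity. Choose one point $x\in A_j$ over each grid cube which meets $\pi_jA_j$. Any grid cube in $\R^n$ meets boundedly many of the corresponding sets $L_j(x)$. Therefore $\cN(\pi_jA_j)\lesssim\delta^\gamma\cN(\pi_jS)$, and \eqref{frostman} gives $\#(P\cap A_j)\lesssim\delta^{\gamma^2-\eta}\#(P\cap S)$.

Thus $P'=(P\cap S)\setminus\bigcup_jA_j$ contains at least half of $P\cap S$. Comparing $S$ with $S_0$ proves \eqref{large}, because $1\le\cN(\pi_jS')\lesssim\delta^{-n}$ for every cell $S'$. Finally, the set $A=((S\cap Q)\setminus A_j)\cap\pi_j^{-1}E$ is covered by at most $\cN(E)$ sets $L_j(x)$ with $x\notin A_j$. So
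\[
\cN(A)\lesssim\delta^{-\gamma-\eta}\cN(E)\cN(S)/\cN(\pi_jS),
\]
and \eqref{frostman} gives \eqref{spread}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{chain}]
Let $P_0$ consist of one point of $\Omega$ in each grid cube meeting $\Omega$, and let $S_0=Q^\delta$. For $i=1,\dots,M$ we construct disjoint classes of generation $i$, each contained in an associated cell. Given a class of generation $i-1$, apply Lemma~\ref{selection} with $s=i/M$, remove the resulting set $P'$, and repeat. Stop when less than a fraction $1/(4M)$ of the class remains. The removed sets are the new classes.

At least three quarters of the points $x\in P_0$ belong to a class $P_i$ of every generation. Write $S_i$ for the corresponding cells, all of which contain $x$. Since $\#P_M\le\cN(S_M)$, inequality \eqref{large} gives
\[
\cN(\Omega)\le\delta^{-O(M\gamma)}\cN(S_M)\prod_{i=1}^M\Big(\frac{\cN(S_{i-1})}{\cN(S_i)}\Big)^{i/M}
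=\delta^{-O(M\gamma)}\prod_{i=0}^{M-1}\cN(S_i)^{1/M}.
\]
Replacing $S_0$ by $S_M$ in the last product costs a factor $\lesssim\delta^{-n/M}$.

Fix $j$ and write $n_i=\cN(\pi_jS_i)$. Let $\rho_i(x)$ be the fraction of points of $P_i$ which $\pi_j$ maps into the same grid cube as $x$. The mean of $1/\rho_0$ over $P_0$ is at most $\cN(\pi_j\Omega)$. The mean of $\rho_i/\rho_{i+1}$ over a class $P_{i+1}\subset P_i$ is the fraction of $P_i$ which is mapped into cubes meeting $\pi_jP_{i+1}$. By \eqref{spread} with $E=(\pi_jS_{i+1})^\delta$, that fraction is at most $\delta^{-O(\gamma)}(n_{i+1}/n_i)^{i/M}$. For $i=0$ this bound is trivial.

By Markov's inequality, there is a point $x$ belonging to all generations at which these bounds hold pointwise, up to bounded factors, for all $i$ and $j$. Also $\rho_M\le\delta^{-O(\gamma)}/n_M$, by \eqref{spread} with $s=1$ and $E$ a single cube. Consequently
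\[
\cN(\pi_j\Omega)\gtrsim\frac1{\rho_M}\prod_{i=0}^{M-1}\frac{\rho_{i+1}}{\rho_i}
\ge\delta^{O(M\gamma)}n_M\prod_{i=0}^{M-1}\Big(\frac{n_i}{n_{i+1}}\Big)^{i/M}
=\delta^{O(M\gamma)}\prod_{i=1}^Mn_i^{1/M}.
\]
Choose $M$ large, and then $\gamma$ small.
\end{proof}

\section{Averaging complex boxes}\label{section:fusion}

In this section and the next, $\delta$ is replaced by a formal variable $\tau$. Let
\[
\cO=\bigcup_{e\ge1}\C[[\tau^{1/e}]],
\]
and let $\K$ be its field of fractions. Write $\ord$ for the order of vanishing in $\tau$. The order of a polynomial or power series over $\K$ is the least order of a coefficient; in each of our power series the denominators $e$ are bounded. An object is \emph{integral} if its order is nonnegative, and \emph{real} if all complex numbers occurring in it are real. For a map $F$ with $l$ components, let $a(F)$ be the least order of an $l\times l$ minor of $DF$.

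Fix real integral polynomial maps $\pi_1,\dots,\pi_m$ in $n$ variables. We discard those with $a(\pi_j)=\infty$, for which all assertions below are trivial. Let $\F\subset\R$ be a countable field containing all numbers occurring in the $\pi_j$. A point of $\cO^n$ is \emph{generic} if the coordinates of its value at $\tau=0$ are algebraically independent over $\F$. Fix a generic point $z_0\in(-1,1)^n\subset\R^n$.

A \emph{box} is a map $\Phi\in\cO[u_1,\dots,u_n]^n$ with $a(\Phi)<\infty$. Its \emph{center} is $\Phi(0)$. For a polynomial $p$ put $v_\Phi(p)=\ord(p\circ\Phi)$. Three operations will be used repeatedly.

\begin{lemma}\label{operations}
\textup{(i)} Let $F\in\cO[u_1,\dots,u_l]^n$ have generic center and $a(F)<\infty$. For a sufficiently general affine map $L:\C^n\to\C^l$, the map $\Phi=F\circ L$ is a box with generic center, and
\[
\ord\det D\Phi(0)=a(\Phi)=a(F),\quad a(\pi_j\circ\Phi)\ge a(\pi_j\circ F),\quad v_\Phi\ge v_F.
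\]

\textup{(ii)} Any generic point is carried to $z_0$ by a ring automorphism of $\cO$ which preserves $\ord$ and fixes all series with coefficients in $\F$.

\textup{(iii)} Let $\Gamma$ be an $n$-tuple of integral power series, and suppose that some $n\times n$ minor of $D\Gamma(0)$ has order at most $b$. Let $\eta>0$ be rational, and let $F$ be the Taylor polynomial of degree $k\ge1$ of $\Gamma(\tau^\eta w)$. Then $a(F)\le b+n\eta$, and
\[
a(\pi_j\circ F)\ge\min(a(\pi_j\circ\Gamma),k\eta),\qquad v_F(p)\ge\min(v_\Gamma(p),k\eta)
\]
for every integral $p$.
\end{lemma}

\begin{proof}
(i) Take the coefficients of $L$ to be algebraically independent over the countable field generated by $\F$ and the numbers occurring in $F$. The assertions about minors follow from the Cauchy--Binet formula. A polynomial over $\F$ which vanishes at $F(L(0))|_{\tau=0}$ vanishes on the whole image of $F|_{\tau=0}$. It then vanishes at $F(0)|_{\tau=0}$, so it is zero.

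(ii) After applying an automorphism of $\C$ over $\F$ to all coefficients, we may assume that the point is $z_0+y$ with $\ord y>0$. Extend the coordinates of $z_0$ to a transcendence basis of $\C$ over $\F$. The partial derivatives with respect to those $n$ coordinates extend to commuting derivations of $\C$. Then
\[
\sum_qc_q\tau^q\longmapsto\sum_q\sum_\beta\frac{\partial^\beta c_q}{\beta!}\,y^\beta\tau^q
\]
is a ring homomorphism which preserves leading terms. By completeness it is an automorphism of each ring $\C[[\tau^{1/e}]]$ containing the coordinates of $y$. It sends $z_0$ to $z_0+y$, and we take its inverse.

(iii) We have $DF(0)=\tau^\eta D\Gamma(0)$, and $F(w)\equiv\Gamma(\tau^\eta w)$ modulo $\tau^{k\eta}$.
\end{proof}

The automorphism in (ii) fixes each $\pi_j$. It therefore moves a generic center to $z_0$ without changing $a(\Phi)$ or $a(\pi_j\circ\Phi)$.

\begin{proposition}\label{fusion}
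Let $\Phi_1,\dots,\Phi_M$ be boxes with center $z_0$. Given $\eta>0$ and a finite set of nonzero polynomials $p$ over $\K$, there is a box $\Psi$ with generic center such that for all $j$ and all these $p$,
\begin{gather*}
a(\Psi)\le\frac1M\sum_ia(\Phi_i)+\eta,\\
a(\pi_j\circ\Psi)\ge\frac1M\sum_ia(\pi_j\circ\Phi_i),\qquad
v_\Psi(p)\ge\frac1M\sum_iv_{\Phi_i}(p).
\end{gather*}
\end{proposition}

\begin{proof}
After multiplying the polynomials $p$ by scalars and replacing $\tau$ by a root, we may assume that all coefficients lie in $\C[[\tau]]$. Let $N$ be an integer greater than all the orders on the right-hand sides, and put $R=\C[\tau]/(\tau^N)$.

\emph{Jets.} Regard $\Phi_i$ as a polynomial map of the complex vector space $R^n$ to itself, and let $V_i$ be the Zariski closure of its image. This variety is irreducible and contains $z_0$. The differential at $u$ is the $R$-linear map $D\Phi_i(u)$. By the Smith normal form, its cokernel has complex dimension at least $a(\Phi_i)$, with equality for general $u\in\C^n$. By generic smoothness, $V_i$ has codimension $a(\Phi_i)$, and its tangent spaces at the points of a dense open set are $R$-submodules. In the same way, the closure of $\pi_j(V_i)$ has codimension $a(\pi_j\circ\Phi_i)$ in $R^{d_j}$.

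\emph{Collision.} For $s\in\C$ let
\[
R_s=\C[\zeta]\big/\big((\zeta^M-s^M)^N\big).
\]
Make this a $\C[[\tau]]$-algebra by setting $\tau=\zeta^M-s^M$. Identify each $R_s$, as a vector space, with the polynomials of degree less than $MN$. Multiplication, and the maps induced by $\pi_j$ and $p$, then depend polynomially on $s$.

For $s\ne0$ the polynomial $\zeta^M-s^M$ has the simple roots $\omega^is$, where $\omega$ is a primitive $M$-th root of unity. The Chinese remainder theorem gives isomorphisms $R_s\cong R^M$ of $\C[[\tau]]$-algebras, regular in $s\ne0$. Use them to embed $\prod_iV_i$ in $R_s^n$, and let $\cV\subset\C\times\C^{nMN}$ be the closure of the resulting family over $s\neq0$.

The variety $\cV$ is irreducible and contains $(s,z_0)$ for all $s$. Let $V\subset R_0^n$ be an irreducible component of its fiber over $s=0$ which contains $z_0$. By the principal ideal theorem, $\dim V=\dim\cV-1$, so
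\begin{equation}\label{codimV}
\operatorname{codim}V=\sum_ia(\Phi_i).
\end{equation}
The closure of the image of $\cV$ under $(s,y)\mapsto(s,\pi_j(y))$ is also irreducible and dominates the $s$-line. Its fiber over $0$ contains $\pi_j(V)$. Hence
\begin{equation}\label{codimpiV}
\operatorname{codim}\overline{\pi_j(V)}\ge\sum_ia(\pi_j\circ\Phi_i).
\end{equation}
For $(s,y)\in\cV$ with $s\ne0$, the polynomial $p(y)$ is divisible by the monic polynomial $\prod_i(\zeta-\omega^is)^{v_{\Phi_i}(p)}$. This is a closed condition. So
\begin{equation}\label{divisible}
\zeta^{\sum_iv_{\Phi_i}(p)}\ \text{ divides }\ p(y)\ \text{ for all }y\in V.
\end{equation}

\emph{Tangent spaces.} We claim that the tangent space of $V$ at a general point is an $R_0$-submodule. In the normalization of $\cV$, choose a divisor which maps onto $V$. At a general point of this divisor, both it and the normalization are smooth, and its map to $V$ is a local biholomorphism. In suitable holomorphic coordinates near such a point, the map to $\cV$ has the form
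\[
(w_0,w)\mapsto(w_0^e,y(w_0,w)),
\]
where $w\mapsto y(0,w)$ is a chart for $V$. For small $w_0\ne0$, the map $w\mapsto y(w_0,w)$ is then an immersion into the fiber $\prod_iV_i$, from a space of the same dimension as that fiber. The image of its differential is therefore stable under multiplication by $\zeta$ for a dense set of $w$. These images have constant dimension, so the claim follows by letting $w_0\to0$.

Since $V$ is irreducible and contains $z_0$, its points outside countably many proper subvarieties have generic value at $\zeta=0$. We choose $y(0,0)$ to be such a point.

\emph{Return to boxes.} Put $\zeta=\tau^{1/M}$, and consider the power series
\[
\Gamma(w,w')=y(0,w)+\zeta^{MN}w',\qquad w'\in\C^n.
\]
For a matrix over $\C[[\zeta]]$ with at least as many columns as rows, the complex dimension of the cokernel is the least order in $\zeta$ of a maximal minor. By the claim, the columns of $D\Gamma(0)$ generate exactly the preimage in $\C[[\zeta]]^n$ of the tangent space of $V$. So by \eqref{codimV}, some maximal minor has order $\frac1M\sum_ia(\Phi_i)$ in $\tau$.

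At every point near $0$, the columns of $D(\pi_j\circ\Gamma)$ generate, modulo $\zeta^{MN}$, the image under $D\pi_j$ of the tangent space of $V$. This image has dimension at most $\dim\overline{\pi_j(V)}$. So \eqref{codimpiV} gives $a(\pi_j\circ\Gamma)\ge\frac1M\sum_ia(\pi_j\circ\Phi_i)$. Likewise \eqref{divisible} gives $v_\Gamma(p)\ge\frac1M\sum_iv_{\Phi_i}(p)$. To obtain $\Psi$, apply Lemma~\ref{operations}(iii) with a small exponent and a large degree, and then Lemma~\ref{operations}(i).
\end{proof}

\section{Descent to real boxes}\label{section:descent}

\begin{proposition}\label{descent}
Suppose that some box with generic center satisfies $a(\Phi)\le b_0$ and $a(\pi_j\circ\Phi)\ge b_j$ for all $j$. Let $\eps\in(0,\frac12)$ be rational. Then there is a real box $\Psi$ with $\ord(\Psi-z_0)>0$ such that
\[
a(\Psi)\le b_0+(2n^2+n+1)\eps,\qquad a(\pi_j\circ\Psi)\ge b_j\ \text{ for all }j.
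\]
Its degree is at most $1+\max_{j\ge1}|b_j|/\eps$.
\end{proposition}

Call a box \emph{admissible} if its center is generic, $a(\Phi)\le b_0+1$, and $a(\pi_j\circ\Phi)\ge b_j$ for all $j$.

Let $k$ be large. Let $\cP$ be a $\K$-vector space which is spanned by polynomials over $\F$ of degree at most $nk$, and which contains all polynomials of degree at most $k$. Put $N=\dim\cP$, so that $N\ge k^n/n!$. Until \S\ref{section:nilpotent} one may take $\cP$ to be the polynomials of degree at most $k$.

The functions $\ord$ and $v_\Phi$ are ultrametric norms on $\cP$, written additively. A basis is \emph{orthogonal} for $v$ if $v(\sum c_ip_i)=\min_i(\ord c_i+v(p_i))$. Our norms have such bases, by the Smith normal form. We use the following standard properties of norms with orthogonal bases; see \cite[\S\S1--3]{be}.

Any two of them have a common orthogonal basis. If $(p_i)$ is orthogonal for both $v$ and $\ord$, then the numbers $v(p_i)-\ord p_i$, arranged in increasing order, are independent of the basis. We denote them by $\lambda_i(v)$. If $v\ge v'$, then $\lambda_i(v)\ge\lambda_i(v')$ for each $i$.

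If $(p_i)$ is orthogonal for $v$ and $v'$, their \emph{midpoint} $v''$ has the same orthogonal basis, with $v''(p_i)=\frac12(v(p_i)+v'(p_i))$. The sum $\sum\lambda_i(v'')$ is the mean of the corresponding sums for $v$ and $v'$. The Bruhat--Tits inequality, which says that the space of norms is CAT(0), reads
\begin{equation}\label{cat}
\sum_i\lambda_i(v'')^2\le\frac12\sum_i\lambda_i(v)^2+\frac12\sum_i\lambda_i(v')^2-\frac14\sum_i\big(v(p_i)-v'(p_i)\big)^2.
\end{equation}

Write $\lambda_i(\Phi)=\lambda_i(v_\Phi)$. These numbers are nonnegative. Fix a basis of $\cP$ consisting of polynomials over $\F$. For each set $I$ of $N$ monomials in $u$, let $\Delta_I$ be the corresponding minor of the matrix of $p\mapsto p\circ\Phi$. Then
\begin{equation}\label{trace}
\sum_i\lambda_i(\Phi)=\min_I\ord\Delta_I\le C_nkN\,a(\Phi).
\end{equation}
To prove the inequality, translate $u$ so that $\det D\Phi(0)$ has order $a(\Phi)$. Enlarging $\cP$ to the space of all polynomials of degree at most $nk$ can only increase the minimum, by Laplace expansion. For that space use the basis $(x-\Phi(0))^\beta$, and let $I$ consist of the monomials of degree at most $nk$. The resulting matrix is block triangular, and its diagonal blocks are symmetric powers of $D\Phi(0)$. Its determinant is a power of $\det D\Phi(0)$, with exponent at most $C_nkN$.

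\begin{lemma}\label{unique}
If $k$ is large enough, there is an admissible box $\Phi$ with center $z_0$ having the following properties.
\begin{enumerate}
\item $\ord\det D\Phi(0)=a(\Phi)\le b_0+\eps$.
\item There is $P\in\cP^n$ such that $P\circ\Phi$ is integral and $\det D(P\circ\Phi)(0)$ has order $0$.
\item If $\Phi'$ is admissible, has center $z_0$, and has the same values of $a$ and of all $\lambda_i$ as $\Phi$, then $|v_\Phi(p)-v_{\Phi'}(p)|\le\eps$ for all nonzero $p\in\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $R=C_nk(b_0+1)$ and $\kappa=(R+1)/\eps$. Let $\varphi(\lambda)=\lambda-\lambda^2/(4NR)$. This function increases for $\lambda\le NR$, and $\frac12\le\varphi'\le1$ on $[0,NR]$. For admissible boxes define
\[
G(\Phi)=\sum_i\varphi(\lambda_i(\Phi))-\kappa Na(\Phi).
\]
By \eqref{trace}, each $\lambda_i$ lies in $[0,NR]$, and so does the sum in this definition. Call $\Phi$ \emph{nearly maximal} if $G(\Phi)>\sup G-\eps^2/(16NR)$. Since $\sup G\ge-\kappa Nb_0$, a nearly maximal box has $a(\Phi)\le b_0+\eps$.

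\emph{Property (3) holds for every nearly maximal box with center $z_0$.} Let $(p_i)$ be orthogonal for both $v_\Phi$ and $v_{\Phi'}$. Apply Proposition~\ref{fusion} to these two boxes and this basis. For small $\eta$ the resulting box $\Psi$ is admissible, and $v_\Psi$ dominates the midpoint norm. By monotonicity and \eqref{cat},
\[
G(\Psi)\ge G(\Phi)+\frac1{16NR}\sum_i\big(v_\Phi(p_i)-v_{\Phi'}(p_i)\big)^2-\kappa N\eta.
\]
Letting $\eta\to0$ shows that the two norms differ by at most $\eps$ on each $p_i$, and hence on every nonzero $p$.

\emph{Some nearly maximal box has properties (1) and (2).} Let $\init(\Phi)\subset\C[u]$ consist of the values at $\tau=0$ of those $p\circ\Phi$, $p\in\cP$, which are integral. This space has dimension $N$. Its nonzero Pl\"ucker coordinates are the leading coefficients of the minors $\Delta_I$ of least order. Call $\Phi$ \emph{tight} if $\init(\Phi)$ contains $n$ algebraically independent polynomials.

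Suppose that $\Phi$ is not tight. The map defined by a basis of $\init(\Phi)$ then has rank less than $n$. Its restriction to a suitable affine hyperplane has the same rank, so restriction to that hyperplane is injective on $\init(\Phi)$. Thus the elements of degree at most $q$ span a space of dimension at most $(q+1)^{n-1}$. Take $q=\lceil4n\kappa\rceil$. Since $q$ grows linearly in $k$, we may fix $k$ so large that $(q+1)^{n-1}\le N/2$.

Now take any nearly maximal box. By Lemma~\ref{operations}(i) we may assume that $\ord\det D\Phi(0)=a(\Phi)$, since an invertible affine substitution over $\C$ does not change $G$. For rational $\eta\ge0$ put $\Phi_\eta(u)=\Phi(\tau^\eta u)$. Then $a(\Phi_\eta)=a(\Phi)+n\eta$, while $a(\pi_j\circ\Phi_\eta)$ and $\lambda_i(\Phi_\eta)$ are nondecreasing in $\eta$. Moreover
\[
\sum_i\lambda_i(\Phi_\eta)=\min_I\big(\ord\Delta_I+\eta|I|\big),
\]
where $|I|$ is the sum of the degrees of the monomials in $I$.

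This function has finitely many linear pieces. In the interior of a piece, the minimizing sets $I$ do not change, and they all have the same $|I|$. So there $\init(\Phi_\eta)$ is constant and invariant under dilations of $u$. It therefore has a homogeneous basis, and the slope is the sum of the degrees in that basis.

On a piece where $\Phi_\eta$ is not tight, the slope is at least $Nq/2\ge2n\kappa N$. Since $\varphi'\ge\frac12$, the function $G(\Phi_\eta)$ does not decrease on that piece as long as $\Phi_\eta$ is admissible. But near maximality forces $a(\Phi_\eta)\le b_0+\eps$. So a tight piece is reached before admissibility fails. By continuity, $\Phi_\eta$ is nearly maximal and tight just beyond the left endpoint of the first such piece.

Algebraically independent polynomials have nonzero Jacobian. A general affine substitution, as in Lemma~\ref{operations}(i), therefore gives (1) and (2). Finally, move the center to $z_0$ by Lemma~\ref{operations}(ii). That automorphism preserves $\cP$, the value of $G$, and properties (1) and (2).
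\end{proof}

\begin{proof}[Proof of Proposition~\ref{descent}]
Take $\Phi$ and $P$ from Lemma~\ref{unique}. Since $z_0$ and the $\pi_j$ are real, property (3) applies to the complex conjugate box $\bar\Phi$. Thus $v_\Phi(\bar P_i)=v_{\bar\Phi}(P_i)\ge-\eps$. Hence $v_\Phi\ge-\eps$ on the real and imaginary parts of each $P_i$.

By multilinearity of the determinant, we can choose $P_i'\in\{\operatorname{Re}P_i,\operatorname{Im}P_i\}$ so that $\det D(P'\circ\Phi)(0)$ has order at most $0$. Put
\[
h=\tau^\eps\big(P'-P'(z_0)\big),\qquad g=h\circ\Phi,\qquad A=Dg(0).
\]
Then $h$ is real, $g$ is integral, $g(0)=0$, and $\ord\det A\le n\eps$. So $\tau^{n\eps}A^{-1}$ is integral. The map
\[
\tilde g(u)=\tau^{-n\eps}A^{-1}g(\tau^{n\eps}u)
\]
equals $u$ plus integral terms of higher degree, and therefore has an integral formal inverse. Define
\[
\psi(w)=\tau^{n\eps}\tilde g^{-1}(\tau^{n\eps}A^{-1}w),\qquad \Gamma=\Phi\circ\psi.
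\]
These series are integral, and
\begin{equation}\label{inverse}
h(\Gamma(w))=\tau^{2n\eps}w,\qquad\Gamma(0)=z_0.
\end{equation}
Since $Dh(z_0)$ is invertible over $\K$, the equations \eqref{inverse} determine $\Gamma$. They are real, so $\Gamma$ is real.

We have $D\psi(0)=\tau^{2n\eps}A^{-1}$, whence $\ord\det D\Gamma(0)\le b_0+(2n^2+1)\eps$. Since $\psi$ is integral, the chain rule gives $a(\pi_j\circ\Gamma)\ge b_j$. Apply Lemma~\ref{operations}(iii) with $\eta=\eps$.
\end{proof}

\section{Merging the cells}

We return to real numbers. Given the maps $\pi_j$ and a vector $b=(b_0,\dots,b_m)$, say that a polynomial map $F$ into $\R^n$ has \emph{type $b$} if
\[
J(F)\ge\delta^{b_0}\quad\text{and}\quad J(\pi_j\circ F)\le\delta^{b_j}\ \text{ for all }j.
\]

\begin{proposition}\label{merge}
Given $n,\eps,L$, there exists $k_2$ such that the following holds. Let $b^1,\dots,b^M\in[-L,L]^{m+1}$ be rational vectors with mean $\bar b$. Let $D<\infty$, and let $\delta$ be small in terms of all these data. Let the $\pi_j$ have degrees and coefficients bounded by $D$. Suppose that for every $i$ and every $x\in Q$ there is a polynomial map $F:\R^{2n}\to\R^n$ of type $b^i$, with degree and coefficients bounded by $D$, such that $F(0)=x$. Then there is a polynomial map $\Psi:Q\to Q$ of degree at most $k_2$ and of type $\bar b+(\eps,-\eps,\dots,-\eps)$.
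\end{proposition}

\begin{proof}
We may assume that $\eps$ is rational. For a fixed $k_2$, the set of $(\delta,\pi_1,\dots,\pi_m)$ which satisfy the hypothesis but not the conclusion is semialgebraic. Suppose that it contains points with $\delta$ arbitrarily small. Its projection to the $\delta$-axis then contains an interval $(0,\delta_1)$. The real elements of $\K$ form a real closed field in which $\tau$ is a positive infinitesimal. By the Tarski--Seidenberg transfer principle, there is a counterexample over that field with $\delta=\tau$.

In this counterexample the $\pi_j$ are real and integral. Choose $\F$ and $z_0$ as in \S\ref{section:fusion}. The hypothesis at $x=z_0$ and Lemma~\ref{operations}(i),(ii) give boxes $\Phi_i$ with center $z_0$ such that $a(\Phi_i)\le b_0^i$ and $a(\pi_j\circ\Phi_i)\ge b^i_j$. Propositions~\ref{fusion} and~\ref{descent} then give a real box with
\[
a(\Psi)<\bar b_0+\eps,\qquad a(\pi_j\circ\Psi)\ge\bar b_j,\qquad\ord(\Psi-z_0)>0.
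\]
It maps $Q$ into $Q$ and has the required type. Its degree has a bound depending only on $n,\eps,L$. If $k_2$ is that bound, we have a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{model}]
It suffices to obtain losses $\delta^{O(\eps)}$, where $1/\eps$ is a large integer. Let $k,M$ be as in Proposition~\ref{chain}, and put $\gamma=\eps/(4nk)$.

\emph{A chart in which $\Omega$ is not concentrated.} Let $k_1=\lceil6n^2/\gamma^2\rceil$. Let $K$ be the supremum of $|\Omega\cap\Theta(Q)|/|\Theta(Q)|^\gamma$ over all polynomial maps $\Theta:Q\to W$ of degree at most $k_1$ with $|\Theta(Q)|>0$.

Suppose that $A\subset W$ has bounded complexity. Apply Lemma~\ref{cover}, with $\rho=\delta^{3n}$ and $\eta=\gamma^2/3n$, to the set $\{x:\{x\}^\rho\subset A\}$. It gives at most $\delta^{-\gamma^2}$ images $\Phi_\nu(Q)\subset A$. By fact (2), they cover all of $A$ except a set of measure $\lesssim\delta^{-\gamma^2}\rho$. Hence
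\begin{equation}\label{top}
|\Omega\cap A|\le\delta^{-\gamma^2}K|A|^\gamma+\delta^{2n}.
\end{equation}
Taking $A=W$ gives $K\gtrsim\delta^{\gamma^2}|\Omega|$.

Choose $\Theta$ for which the ratio is at least $K/2$, and put $\mu=|\Omega\cap\Theta(Q)|$. Then $\mu^{1-\gamma}\ge K/2$, so $\mu\ge\delta^{O(\gamma)}|\Omega|$. By \eqref{top} and Lemma~\ref{volume},
\begin{equation}\label{dense}
|\Omega\cap A|\gtrsim\mu\quad\Longrightarrow\quad|A|\gtrsim\delta^\gamma J(\Theta).
\end{equation}
Let $U_0=\{x\in Q:|\det D\Theta(x)|\ge\delta^{2\gamma}J(\Theta)\}$. Applying \eqref{dense} to $\Theta(Q\setminus U_0)$ shows that $|\Omega\cap\Theta(U_0)|\ge\mu/2$.

\emph{Cells through every point of a cube.} Put $\tilde\pi_j=\pi_j\circ\Theta$. These maps have bounded degrees and coefficients. For each $b\in(\eps\mathbb Z\cap[-1,n+1])^{m+1}$, let $U(b)$ be the union of the images of all cell maps of degree $k$ which have type $b$ relative to the $\tilde\pi_j$. These are boundedly many sets of bounded complexity.

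They partition $U_0$ into boundedly many pieces, and one piece $U$ has $|\Omega\cap\Theta(U)|\gtrsim\mu$. By \eqref{dense} and Lemma~\ref{volume}, $|U|\gtrsim\delta^\gamma$. So by fact (2), $U$ contains a cube $x_0+rQ$ with $r=\delta^{2\gamma}$.

The set $\Omega'=U\cap\Theta^{-1}(\Omega)$ has measure $\gtrsim\mu/J(\Theta)$. Apply Proposition~\ref{chain} to $\Omega'$ and the maps $\tilde\pi_j$. This is legitimate because $k$ and $M$ do not depend on the degrees of the maps. By \eqref{celldata}, the resulting cell maps have types $b^1,\dots,b^M$ in the above finite set, whose mean satisfies
\begin{equation}\label{meantype}
\delta^{\bar b_0}\ge\delta^{O(\eps)}|\Omega|/J(\Theta),\qquad
\delta^{\bar b_j}\le\delta^{-O(\eps)}|\pi_j(\Omega)^\delta|.
\end{equation}
Each of these cells meets $U$. Therefore $U\subset U(b^i)$ for every $i$.

\emph{Conclusion.} Given $x\in Q$ and $i$, choose a cell map $F$ of type $b^i$ and a point $u_0\in Q\times Q$ with $F(u_0)=x_0+rx$. Set
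\[
F'(u)=r^{-1}\big(F(u_0+ru)-x_0\big),\qquad\pi'_j(y)=\tilde\pi_j(x_0+ry).
\]
These maps have bounded coefficients, and $F'(0)=x$. Moreover
\[
J(F')\gtrsim r^{nk}J(F)=\delta^{\eps/2}J(F),\qquad
J(\pi_j'\circ F')\lesssim r^{d_j}J(\tilde\pi_j\circ F).
\]
Thus $F'$ has type $b^i+(\eps,0,\dots,0)$ relative to the $\pi'_j$, and Proposition~\ref{merge} supplies a map $\Psi:Q\to Q$.

Put $\Phi=\Theta(x_0+r\Psi)$ and $B=\Phi(Q)\subset W$. The degree of $\Phi$ is at most $k_1k_2$, which depends only on $n,m,\eps$. Since $x_0+rQ\subset U_0$, Lemma~\ref{volume} gives
\[
|B|\gtrsim\delta^{2\gamma}J(\Theta)\,r^n\delta^{\bar b_0+2\eps},\qquad
|\pi_j(B)|\sim J(\pi'_j\circ\Psi)\le\delta^{\bar b_j-\eps}.
\]
Together with \eqref{meantype}, these inequalities prove the theorem.
\end{proof}

\section{Almost-extremals}

The hypothesis \eqref{improving} is used only through the following consequence. Let $T$ be the transform defined by $\tilde\cI$, with a smooth compactly supported nonnegative cutoff equal to $1$ on $\cI$. If $\tilde\cI$ is $L^p$-improving, then $T$ and its transpose map $L^2$ boundedly to the Sobolev space $H^s$ for some $s\in(0,1]$. This is part of the equivalence between $L^p$ improvement, curvature and smoothing established in \cite[\S\S8--9]{cnsw}; see also \cite{seeger} and \cite[\S2.1]{christ}.

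\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Adjusting measures.} Let $F\subset X$ and $F^\star\subset X^\star$ have positive measures and bounded complexity. Cut them by parallel hyperplanes into pieces of measures at most $t$ and $t_\star$, and select the pair of pieces with the most incidences. Enlarge each selected piece by the part of its ball lying in a suitable half-space. This gives sets of bounded complexity with $|E|=t$, $|E^\star|=t_\star$ and
\begin{equation}\label{slicing}
\cT(E,E^\star)\ge\frac{\cT(F,F^\star)}{\lceil|F|/t\rceil\,\lceil|F^\star|/t_\star\rceil}.
\end{equation}
Taking $F=X$ and $F^\star=X^\star$ shows that $\Lambda=\Lambda(t,t_\star)\gtrsim tt_\star$. It also proves the theorem when $tt_\star$ is bounded below. We may therefore assume that $tt_\star$ is small. Put $\delta=(tt_\star)^{2/s}$.

\emph{Discretization.} Choose sets of measures $t,t_\star$ with at least $\Lambda/2$ incidences. Replace their characteristic functions by their averages over the cubes of the $\delta$-grid. By the smoothing property, this changes the bilinear form of $T$ by $\lesssim\delta^s$. Discard every cube whose $3\delta$-neighborhood is not contained in the corresponding ball. This changes the form by $\lesssim\delta$. Both errors are much smaller than $\Lambda$.

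The form is linear in the values of each function on the remaining cubes. Those values lie in $[0,1]$, and for the first function their sum is at most $t\delta^{-d}$. We may therefore replace that function by the characteristic function of at most $\lceil t\delta^{-d}\rceil$ of the remaining cubes without decreasing the form. Treat the second function in the same way. We obtain unions of cubes $F,F^\star$ with
\[
|F|\le2t,\qquad|F^\star|\le2t_\star,\qquad\cT(F,F^\star)\ge\Lambda/4,
\]
whose $3\delta$-neighborhoods lie in $X$ and $X^\star$.

\emph{Reduction to polynomials.} Let $n=\dim\cI$ and $\rho=\delta^\eps$. Cover $\cI$ by $\lesssim\rho^{-n}$ cubes of side $\rho$ in finitely many fixed coordinate charts of $\tilde\cI$. One of these cubes carries $\gtrsim\rho^n\Lambda$ of the incidences between $F$ and $F^\star$. Rescale it to $Q$, and let $\Omega\subset Q$ be the set of points lying over $F\times F^\star$. Then $|\Omega|\gtrsim\Lambda$, so $|\Omega|\ge\delta^n$.

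On $Q$, the two projections differ by at most $\delta$ from their Taylor polynomials $\pi_1,\pi_2$ of degree $\lceil1/\eps\rceil$. These polynomials have bounded coefficients. The set
\[
W=\big\{z\in Q:\{\pi_1z\}^\delta\subset X,\ \{\pi_2z\}^\delta\subset X^\star\big\}
\]
has bounded complexity and contains $\Omega$. Also $|\pi_1(\Omega)^\delta|\le|F^{2\delta}|\lesssim t$, and likewise $|\pi_2(\Omega)^\delta|\lesssim t_\star$.

Let $B\subset W$ be given by Theorem~\ref{model}, and put $F_j=\pi_j(B)^\delta$. These sets have bounded complexity and lie in $X$ and $X^\star$ respectively. By fact (2), $|F_1|\lesssim\delta^{-\eps}t$ and $|F_2|\lesssim\delta^{-\eps}t_\star$. They contain the true projections of $B$, so
\[
\cT(F_1,F_2)\gtrsim\rho^n|B|\gtrsim\delta^{(n+1)\eps}\Lambda.
\]
Now \eqref{slicing} gives a pair with the prescribed measures and $\gtrsim\delta^{(n+3)\eps}\Lambda$ incidences. Since $\delta$ is a fixed power of $tt_\star$ and $\eps$ is arbitrary, the proof is complete.
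\end{proof}

\section{On nilpotent groups}\label{section:nilpotent}

In \S\ref{section:descent}, near uniqueness was applied to complex conjugation. It applies equally to other symmetries.

\begin{proof}[Proof of Theorem~\ref{nilpotent}]
By Theorem~\ref{model} and Lemma~\ref{volume}, it suffices to prove the following for each of finitely many rational types $b$. If some polynomial map $Q\to Q$ of bounded degree has type $b$, then some linear map of type $b+O(\eps)$ has image $B\subset Q$ with $[B,B]\subset B$. As in Proposition~\ref{merge}, we need only verify this over the real Puiseux series, with $\delta=\tau$.

Let $\F$ contain the structure constants of $G$. Let $\cP$ be spanned by the left translates of the polynomials of degree at most $k$. Translates by points of $\F^n$ suffice, and they have degree at most $nk$, so this space is allowed in \S\ref{section:descent}. Left translation by a point of $\cO^n$ acts on $G$ and on each $G/H_j$ by integral polynomial automorphisms of Jacobian one. It preserves $\cP$ and the norm $\ord$. It therefore preserves $a(\Phi)$, $a(\pi_j\circ\Phi)$ and $\lambda_i(\Phi)$. In particular the given box can be translated to have center $z_0$, so \S\ref{section:descent} applies.

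Take $\Phi,h,\Gamma$ from the proof of Proposition~\ref{descent}. For $c\in\C^n$, Lemma~\ref{unique}(3) applies to the box $u\mapsto z_0\Phi(c)^{-1}\Phi(u+c)$, where products and inverses are taken in $G$. Since $h\circ\Phi$ is integral, the polynomial
\[
(u',u)\mapsto h\big(z_0\Phi(u')^{-1}\Phi(u)\big)
\]
has order at least $-\eps$.

Put $\Gamma_0=z_0^{-1}\Gamma$ and $A_0=D\Gamma_0(0)$. By \eqref{inverse}, the operation $(x',x)\mapsto x'^{-1}x$, expressed in the chart $\Gamma_0$, has order at least $-(2n+1)\eps$. The antisymmetric part of its bilinear term is $-\frac12A_0^{-1}[A_0w',A_0w]$. Hence the structure constants in the basis formed by the columns of $A_1=\tau^{(2n+2)\eps}A_0$ have positive order. The set $B=A_1(Q)$ thus satisfies $[B,B]\subset B\subset Q$, and $a(A_1)\le b_0+O(\eps)$.

It remains to bound the images. The differential of $u\mapsto\exp(A_1u)$, translated on the left to the identity, is
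\[
\sum_{l\ge0}\frac{(-\operatorname{ad}A_1u)^l}{(l+1)!}\,A_1.
\]
This is $A_1$ times an integral matrix. So $a(\pi_j\circ A_1)$ is at least the least order of a maximal minor of $D\pi_j(0)A_0$. That order is at least $a(\pi_j\circ\Gamma_0)\ge b_j$.
\end{proof}

\end{document}
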